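\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\half}{{\textstyle\frac12}}

\begin{document}

\title[Entropy and rates of mixing]{Entropy and rates of mixing for generic smooth flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary smooth flow on a closed manifold, with an ergodic measure of positive
entropy. We show that after a $C^\infty$-generic time change, the correlations of generic smooth
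observables decay no faster than $e^{-ht/2}$, where $h$ is the entropy of the new flow. No
hyperbolicity is assumed: fixed points and vanishing Lyapunov exponents are allowed. For volume
preserving flows the exponent can be improved to a pressure, which is the value predicted by the
diagonal approximation. In particular, superexponential mixing is never a generic property in the
time changes of a volume preserving flow.
\end{abstract}

\maketitle

\section{Introduction}

The statistical study of flows is more delicate than that of diffeomorphisms, because nothing is
expanded or contracted along the orbits. Much work has gone into proving exponential mixing in
spite of this neutral direction. This paper deals with the opposite question: does the neutral
direction put a limit on the speed of mixing?

Let $M$ be a closed Riemannian manifold of dimension $d$, let $X$ be a $C^\infty$ vector field with
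flow $\phi_t$, and let $\mu$ be an invariant Borel probability measure. For real valued
$f,g\in C^\infty(M)$, the correlation function is
$$C_{f,g}(t)=\int_M (f\circ\phi_t)\,g\,d\mu-\int_M f\,d\mu\int_M g\,d\mu .$$
The \emph{mixing exponent} is the supremum of the numbers $\gamma\ge0$ such that
$C_{f,g}(t)=O(e^{-\gamma t})$ as $t\to+\infty$ for all smooth $f,g$. Mixing is
\emph{superexponential} when this exponent is infinite.

For diffeomorphisms there is no speed limit. Ergodic toral automorphisms mix superexponentially
\cite{Lind}, and so do some nonlinear Anosov maps \cite{Sh}. By spectral stability \cite{GL}, the
mixing exponent is as large as one wishes on a whole neighbourhood of a hyperbolic toral
automorphism, while the entropy stays bounded.

Flows behave differently, at least when they are uniformly hyperbolic. Naud obtained exponential
lower bounds for analytic expanding semiflows \cite{N1}, and for their discrete time analogues, the
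compact group extensions of expanding maps \cite{N2}. Jin and Zworski \cite{JZ} proved that every
smooth Anosov flow has infinitely many resonances in some strip, and Jin and Tao \cite{JT} treated
Axiom A flows. In Naud's appendix to \cite{JZ}, the width of the strip is a multiple of
$|P(-2J^u)|$ which grows with the dimension. Here $P$ is the topological pressure and $J^u$ is the
infinitesimal unstable Jacobian. The expected generic value of this multiple is $\half$. It is
given by the diagonal approximation of Dolgopyat and Pollicott \cite{DP}; see also the conjecture of
Faure and Weich \cite{FW}. Finer results are available for contact Anosov flows \cite{FT}.

All these works rest on a discrete spectrum of resonances, and hence on uniform hyperbolicity.
Exponential mixing is now known well beyond that setting, for instance for the Lorenz attractor
\cite{AM}, for a volume preserving flow on the three-torus \cite{JiZh}, and for time changes of a
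class of partially hyperbolic homogeneous flows \cite{TC}. For a general flow, the closest result
that we know is the theorem of Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR}: exponential
mixing of a smooth measure forces positive entropy. That theorem also holds for diffeomorphisms, so
it cannot bound the mixing exponent. We show here that, generically, \emph{half the entropy} is such
a bound, whatever the flow.

\bigskip\noindent
We now state the results. Let $\RR$ be the set of positive functions in $C^\infty(M)$. It is open in
a Fr\'echet space, hence a Baire space. For $\rho\in\RR$, the \emph{time change} $\phi^\rho_t$ is the
flow of $X/\rho$. It preserves $\mu_\rho=\rho\mu/\mu(\rho)$, where $\mu(\rho)=\int\rho\,d\mu$. We write
$C^\rho_{f,g}$ and $\gamma(\rho)$ for its correlation function and its mixing exponent.

If $\nu$ is an ergodic invariant measure, $h(\nu)$ is the entropy of $\phi_1$, and $\chi(\nu)$ is the
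sum of the positive Lyapunov exponents, with multiplicity. When $(\phi_t,\nu)$ is replaced by
$(\phi_t^\rho,\nu_\rho)$, both numbers are divided by $\nu(\rho)$; for the entropy this is Abramov's
formula \cite{Ab}. A measure is \emph{smooth} if it has a positive $C^\infty$ density.

\begin{thm}\label{main1}
Assume that $\mu$ is ergodic and that $h(\mu)>0$. Let
$$\Gamma(\rho)=\frac{h(\mu)}{2\mu(\rho)}$$
be half the entropy of $(\phi^\rho_t,\mu_\rho)$. Then $\gamma(\rho)\le\Gamma(\rho)$ for all $\rho$ in a
residual subset of $\RR$. Moreover, for each such $\rho$, the pairs $(f,g)$ with
$$\limsup_{t\to+\infty}|C^\rho_{f,g}(t)|^{1/t}\ \ge\ e^{-\Gamma(\rho)}$$
form a residual subset of $C^\infty(M)\times C^\infty(M)$.
\end{thm}

When $\mu$ is smooth, every other invariant measure gives a bound as well.

\begin{thm}\label{main2}
Assume that $\mu$ is smooth. Then the conclusions of Theorem \ref{main1} hold with
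$$\Gamma(\rho)=\inf_\nu\ \frac{\chi(\nu)-\half h(\nu)}{\nu(\rho)},$$
the infimum being taken over all ergodic invariant measures $\nu$ with $h(\nu)>0$.
\end{thm}

\begin{cor}\label{main3}
Let $M$ be connected and let $\mu$ be a smooth probability measure. The mixing exponent is at most
half the entropy
\begin{enumerate}[\rm(i)]
\item for a residual set of time changes of any given smooth flow preserving $\mu$;
\item for a residual set in the space of all $C^\infty$ vector fields preserving $\mu$.
\end{enumerate}
In particular, superexponential mixing is meagre in both spaces.
\end{cor}

\noindent{\bf Remarks.}
For a volume preserving Anosov flow, the infimum in Theorem \ref{main2} equals $-\half P(-2J^u)$,
computed for $\phi^\rho_t$, because the equilibrium state of $-2J^u$ has positive entropy. This is the
predicted value. The constant $\half$ of Theorem \ref{main1} is attained by the geodesic flow of a
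closed hyperbolic surface with no eigenvalue in $(0,\frac14)$, see \cite{Ra}.

Our results are generic in the sense of Baire, and they are lower bounds on correlations only. We
do not decide whether some exceptional smooth flow can mix superexponentially.

\bigskip\noindent
In the generality of Theorem \ref{main1} there are no resonances and no trace formula, and most
orbits are out of reach of any estimate. We therefore make those orbits disappear. The clock is
perturbed independently on many tiny cells of a cross section, and we take a Walsh coefficient of
the correlation function. Every orbit which misses one of the selected cells cancels exactly. Pesin
theory shows that the remaining orbits follow a single reference orbit, so that they all contribute
with the same phase. Finally, a mean square is bounded from below by its diagonal terms. This last
device is the one which produces the pressure of the doubled potential in \cite{N1,N2}. Random
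perturbations of the roof function were used by Gossart \cite{Go} to study flat traces of partially
expanding maps.

\bigskip\noindent
The paper is organized as follows. In \S2 we reduce the three statements to a local one. In \S3 we
carry out the main computation in a finite model. Sections \S4 and \S5 contain the estimates on
typical orbits: shadowing, measure of Bowen balls, and absence of close returns. The local statement
is proved in \S6.

\section{Time changes and uniform estimates}

Given $\gamma>0$ and $r,K\in\N$, we say that $\rho$ satisfies $\mathrm E(\gamma,r,K)$ if
$$|C^\rho_{f,g}(t)|\le Ke^{-\gamma t}\|f\|_{C^r}\|g\|_{C^r}
\qquad\text{for all } f,g\in C^\infty(M),\ t\ge0 .$$
This is a closed condition, since $C^\rho_{f,g}(t)$ is continuous in $\rho$. The key result says that
it cannot hold on an open set when $\gamma$ is too large.

\begin{thm}\label{key}
Let $\nu$ be an ergodic invariant measure with $h=h(\nu)>0$. Assume that
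\begin{enumerate}[\rm(a)]
\item either $\nu=\mu$, in which case we set $\Lambda=h$,
\item or $\mu$ is smooth, in which case we set $\Lambda=\chi(\nu)$.
\end{enumerate}
If every $\rho$ in a neighbourhood of $1$ satisfies $\mathrm E(\gamma,r,K)$, then
$\gamma\le\Lambda-\half h$.
\end{thm}

To deduce the results of the introduction we need the following form of the uniform boundedness
principle.

\begin{lem}\label{bs}
Fix $\rho$ and $\gamma$. If $\mathrm E(\gamma,r,K)$ fails for all $r,K$, then
$\sup_{t\ge0}e^{\gamma t}|C^\rho_{f,g}(t)|=\infty$ for a residual set of pairs $(f,g)$.
\end{lem}

\noindent{\it Proof.} Otherwise, for some $K$, the closed set of pairs where the supremum is at most
$K$ has an interior point $(f_0,g_0)$. By bilinearity,
$$C^\rho_{f,g}=C^\rho_{f_0+f,g_0+g}-C^\rho_{f_0+f,g_0}-C^\rho_{f_0,g_0+g}+C^\rho_{f_0,g_0}.$$
The supremum is therefore at most $4K$ when $f$ and $g$ are small in some $C^r$ norm. Homogeneity
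gives $\mathrm E(\gamma,r,K')$ for some $K'$. $\square$

\bigskip\noindent
{\it Proof of Theorems \ref{main1} and \ref{main2}.} In both cases $\Gamma$ is upper semicontinuous,
so the set $\{\Gamma<\gamma\}$ is open. We claim that
$$\mathcal E(\gamma,r,K)=\{\rho\in\RR\ :\ \Gamma(\rho)<\gamma\text{ and $\rho$ satisfies }
\mathrm E(\gamma,r,K)\}$$
is nowhere dense. Being relatively closed in an open set, it would otherwise have an interior point
$\rho_0$. Choose $\nu$ as in (a) or (b) such that
$$\frac{\Lambda-\half h(\nu)}{\nu(\rho_0)}<\gamma .$$
The time change of $X/\rho_0$ by $\rho$ is the time change of $X$ by $\rho\rho_0$. Hence Theorem
\ref{key} applies to $X/\rho_0$, $\mu_{\rho_0}$ and $\nu_{\rho_0}$, and it gives the opposite
inequality. This proves the claim.

Now let $\rho$ lie outside all the sets $\mathcal E(\gamma,r,K)$ with $\gamma$ rational. We conclude by
applying Lemma \ref{bs} to each rational $\gamma>\Gamma(\rho)$. $\square$

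\bigskip\noindent
{\it Proof of Corollary \ref{main3}.} We use the following result of \cite{DKR}: a smooth
diffeomorphism which mixes exponentially on some $C^r(M)$, with respect to a smooth measure, has
positive entropy. By Lemma \ref{bs}, it applies to the time one map of any volume preserving flow
with positive mixing exponent. Thus $\gamma(\rho)=0$ for all $\rho$ unless $\mu$ is ergodic with
positive entropy, and (i) follows from Theorem \ref{main1}.

For (ii) we repeat the Baire argument in the space of vector fields preserving $\mu$. By Pesin's
formula \cite{BP}, the entropy equals
$$\inf_{n\ge1}\ \frac1n\int_M\log\max_{0\le j\le d}\|\wedge^jD\phi_n\|\,d\mu ,$$
which is upper semicontinuous in $X$. It is then enough to rule out a field $X$ of entropy less than
$2\gamma$, a whole neighbourhood of which satisfies the estimate $\mathrm E(\gamma,r,K)$. Such a field
is ergodic and has positive entropy. For $\rho$ close to $1$, Moser's construction \cite{Mo} gives a
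diffeomorphism $\Psi$, $C^\infty$-close to the identity, with $\Psi_*\mu_\rho=\mu$. The field
$\Psi_*(X/\rho)$ preserves $\mu$ and is close to $X$. So all $\rho$ near $1$ satisfy
$\mathrm E(\gamma,r,K')$ for a fixed $K'$, which contradicts Theorem \ref{key}. $\square$

\bigskip\noindent
We end this section with the formula through which $\mathrm E(\gamma,r,K)$ will be used. Set
$$\rho^{(u)}(y)=\int_0^u\rho(\phi_sy)\,ds ,$$
so that $\phi^\rho_t(y)=\phi_u(y)$ when $t=\rho^{(u)}(y)$. Let $\psi$ be a bounded function with compact
support in $(0,\infty)$ and $\int\psi=0$. The change of variable $t=\rho^{(u)}(y)$ gives, for all
smooth $F,G$,
\begin{equation}\label{cov}
\int_M\!\int_0^\infty\psi\big(\rho^{(u)}(y)\big)F(\phi_uy)G(y)\,du\,d\mu(y)
=\mu(\rho)\int_0^\infty\psi(t)\,C^\rho_{F/\rho,G/\rho}(t)\,dt .
\end{equation}
On the left hand side, $\rho$ appears only in the argument of $\psi$.

\section{The simplest case of a finite sum over paths}

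This section fixes some notation and shows the mechanism of the proof without any dynamics. Let
$\PP$ be a finite set, whose elements are called \emph{cells}. We denote by $\E$ the average over
$\theta\in\{-1,1\}^\PP$. The Walsh coefficients of a function $I(\theta)$ are
$$\widehat I(S)=\E\Big[I(\theta)\prod_{p\in S}\theta_p\Big],\qquad S\subset\PP .$$
By Parseval's identity,
\begin{equation}\label{parseval}
\max_\theta|I(\theta)|^2\ \ge\ \sum_{S\subset\PP}|\widehat I(S)|^2 .
\end{equation}
For real numbers $A_p$, the independence of the signs gives
\begin{equation}\label{walsh}
\E\Big[e^{i\sum_p\theta_pA_p}\prod_{p\in S}\theta_p\Big]
=i^{|S|}\prod_{p\in S}\sin A_p\prod_{p\notin S}\cos A_p .
\end{equation}

Think of a path as the set of cells that it visits. Let $\CC$ be a family of distinct paths, each
made of $L$ cells, with masses $m_S>0$. Consider
$$I(\theta)=\sum_{S\in\CC}m_S\,e^{i\sum_{p\in S}\theta_p}+J(\theta),$$
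where $J$ is any linear combination of similar terms, coming from paths which contain no member of
$\CC$. Fix $S\in\CC$. Every path other than $S$ misses a cell of $S$, so \eqref{walsh} gives
$\widehat I(S)=(i\sin1)^Lm_S$. By \eqref{parseval},
$$\max_\theta|I(\theta)|\ \ge\ (\sin1)^L\Big(\sum_{S\in\CC}m_S^2\Big)^{1/2}.$$
With $e^{hn}$ paths of mass $e^{-\Lambda n}$, and $L\le\tau n$, the right hand side is at least
$e^{-(\Lambda-h/2+\tau)n}$. For small $\tau$, this is the exponent of Theorem \ref{key}. Note that the
size of $J$ plays no role.

\section{Lyapunov exponents and a priori bounds on Bowen balls}

From now on $\mu$, $\nu$, $h$ and $\Lambda$ are as in Theorem \ref{key}. Since $\nu$ is ergodic and
$h>0$, fixed points and periodic points form a $\nu$-null set. We choose $\lambda\ge1$ such that
$\phi_t$ is $e^{\lambda|t|}$-Lipschitz for all $t$. The Bowen balls are
$$B_t(x,\delta)=\{y\in M\ :\ \dist(\phi_sx,\phi_sy)\le\delta\ \text{ for all }0\le s\le t\}.$$
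If only integer times $s$ are used, the radius changes by a factor at most $e^\lambda$.

At $\nu$-almost every point, the theorem of Oseledets gives an invariant splitting $E^{cs}\oplus E^u$,
corresponding to the nonpositive and the positive exponents. Let $\pi^{cs},\pi^u$ be the associated
projections. As $D\phi_tX=X\circ\phi_t$ is bounded, $X$ lies in $E^{cs}$. We write $x_j=\phi_jx$.

Given $n\in\N$ and $\varepsilon>0$, put $N=e^{\varepsilon n}$. We call $x$
\emph{$(n,\varepsilon)$-tempered} if
$$\|D\phi_{j-i}\,\pi^{cs}(x_i)\|\le N,\qquad\|D\phi_{i-j}\,\pi^u(x_j)\|\le N
\qquad(0\le i\le j\le n),$$
and if $|X(\phi_tx)|\ge N^{-1}$ for all $t\in[0,2n]$. For each $\varepsilon>0$, almost every point is
$(n,\varepsilon)$-tempered for all large $n$. Indeed, the first two bounds follow from the tempered
form of the theorem of Oseledets \cite{BP}. The last one holds because $t^{-1}\log|X(\phi_tx)|$
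converges almost everywhere, and its limit is $0$ by recurrence.

For small $v\in T_{x_i}M$, write
$$\exp_{x_{i+1}}^{-1}\circ\,\phi_1\circ\exp_{x_i}(v)=D\phi_1v+e_i(v),\qquad|e_i(v)|\le C|v|^2 .$$
Let $w\in E^{cs}(x_0)$ and $z\in E^u(x_n)$. A sequence of small vectors $v_0,\dots,v_n$ represents an
orbit of $\phi_1$ with $\pi^{cs}v_0=w$ and $\pi^uv_n=z$ if and only if, for all $j$,
\begin{equation}\label{duhamel}
\begin{split}
v_j=D\phi_jw+D\phi_{j-n}z&+\sum_{0\le i<j}D\phi_{j-i-1}\,\pi^{cs}e_i(v_i)\\
&-\sum_{j\le i<n}D\phi_{j-i-1}\,\pi^ue_i(v_i).
\end{split}
\end{equation}
We draw two consequences. The first one says that an orbit which stays exponentially close to a
tempered orbit is controlled by its end points, and so is its duration.

\begin{lem}\label{shadow}
Fix $\kappa>0$ and $0<\varepsilon\le\kappa/100$, and put $\eta=e^{-\kappa n}$. The following holds for
all large $n$, all $(n,\varepsilon)$-tempered points $x$ and all $0<\delta\le\eta$. If
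$$y\in B_n(x,\eta^{1/3}),\quad|u-n|\le\eta^{1/3},\quad
\dist(y,x)\le5\delta,\quad\dist(\phi_uy,x_n)\le5\delta,$$
then $y\in B_n(x,\delta\eta^{-1/4})$ and $|u-n|\le\delta\eta^{-1/4}$.
\end{lem}

\noindent{\it Proof.} Set $v_j=\exp_{x_j}^{-1}(\phi_jy)$ and $s=n-u$. Let $V=\max_j|v_j|$ and
$W=V+|s|$, so that $W\le2\eta^{1/3}$. Since $\phi_ny=\phi_s(\phi_uy)$, we have
$$v_n=sX(x_n)+O(\delta+s^2).$$
The projection $\pi^u$ kills $X(x_n)$, so \eqref{duhamel} gives $V\le CnN(\delta+W^2)$. The expansion
of $v_n$ also gives $|s|\le CN(V+\delta+s^2)$. Altogether,
$$W\le CnN^2(\delta+W^2).$$
As $N^2\le\eta^{-1/50}$, we have $CnN^2W\le\half$ for large $n$. Hence $W\le2CnN^2\delta$, and this
is less than $e^{-\lambda}\delta\eta^{-1/4}$ for large $n$. $\square$

\bigskip\noindent
The second consequence is a lower bound for the measure of Bowen balls of exponentially small
radius.

\begin{propo}\label{mass}
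For every $\tau>0$ there is $\kappa_1>0$ such that, for all $0<\kappa\le\kappa_1$,
$$\liminf_{n\to\infty}\ \nu\big\{x\ :\ \mu\big(B_n(x,e^{-\kappa n})\big)\ge e^{-(\Lambda+\tau)n}\big\}
\ \ge\ \tfrac9{10}.$$
\end{propo}

\noindent{\it Proof.} In case (a) we use a theorem of Ben Ovadia and Rodriguez Hertz \cite{BR}. For a
$C^{1+\beta}$ diffeomorphism of a closed manifold and an invariant probability measure $\mu$, it
states that
$$\lim_{\kappa\to0}\ \limsup_{n\to\infty}\ -\frac1n\log\mu\big(B_n(x,e^{-\kappa n})\big)$$
is almost everywhere equal to the Brin--Katok local entropy. For $\phi_1$, the local entropy is
invariant under the flow. It is therefore constant, and equal to its integral $h$ \cite{BK}. The
claim follows, because the upper limit is monotone in $\kappa$.

Consider now case (b). Let $d_u=\dim E^u$, and put $\delta=e^{-\kappa n}$ and
$\varepsilon=\kappa/10$. The cocycle $a_t=\log\|\wedge^{d_u}D\phi_t\|$ is subadditive, and we can fix
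$m$ with $m^{-1}\int a_m\,d\nu\le\Lambda+\tau/8$. Cutting $[0,n]$ into blocks of length $m$ and
averaging over the position of the first block, we get
$$a_n(y)\le\frac1m\int_0^na_m(\phi_ty)\,dt+C .$$
By uniform continuity of $a_m$ and Birkhoff's theorem, for almost every $x$ and all large $n$,
\begin{equation}\label{jac}
a_n(y)\le(\Lambda+\tau/4)\,n\qquad\text{for all }y\in B_n(x,\delta).
\end{equation}

Let $x$ be $(n,\varepsilon)$-tempered and satisfy \eqref{jac}. If $|w|,|z|\le\delta^2$ and
$\max_j|v_j|\le\delta^{3/2}$, the right hand side of \eqref{duhamel} is bounded by
$2N\delta^2+CnN\delta^3\le\delta^{3/2}$. By Brouwer's theorem, \eqref{duhamel} has a solution in this
range. For $|w|\le\delta^2$, set
$$D_w=\{v\in E^u(x)\ :\ |w+v|\le\delta,\ \exp_x(w+v)\in B_n(x,\delta)\}.$$
We have just shown that the image of $D_w$ under the map
$$v\longmapsto\pi^u\exp_{x_n}^{-1}\phi_n\exp_x(w+v)$$
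contains the ball of radius $\delta^2$ in $E^u(x_n)$. By \eqref{jac}, the Jacobian of this map on
$D_w$ is at most $CN^de^{(\Lambda+\tau/4)n}$. The $d_u$-dimensional volume of $D_w$ is thus at least
$c\,\delta^{2d_u}N^{-d}e^{-(\Lambda+\tau/4)n}$.

It remains to integrate over $w$. The map $(w,v)\mapsto w+v$ has Jacobian at least $cN^{-d}$, since
its inverse has norm at most $2N$. As $\mu$ is smooth,
$$\mu\big(B_n(x,\delta)\big)\ge c\,\delta^{2d}N^{-2d}e^{-(\Lambda+\tau/4)n},$$
and we can take $\kappa_1=\tau/(8d)$. $\square$

\section{Entropy and close returns}

We shall use the theorem of Brin and Katok \cite{BK} in the following form. As we saw above, the
local entropy of $\nu$ is $h$ almost everywhere. Hence for every $\sigma>0$ there are $\delta_1>0$,
$C>0$ and a set $Z$ with $\nu(Z)\ge1-\sigma$, such that for all $x\in Z$ and $t\ge0$,
\begin{equation}\label{bk}
\nu\big(B_t(x,\delta_1/2)\big)\ge C^{-1}e^{-(h+\sigma)t},\qquad
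\nu\big(B_t(x,2\delta_1)\big)\le Ce^{-(h-\sigma)t}.
\end{equation}

The next result says that a typical orbit of length $2n$ does not come exponentially close to
itself. As in the return time theorem of Ornstein and Weiss \cite{OW}, the reason is that a repeated
piece of orbit carries no entropy.

\begin{propo}\label{simple}
Fix $\kappa>0$ and put $\eta=e^{-\kappa n}$. As $n\to\infty$, the $\nu$-measure of the set of points
$x$ such that
\begin{equation}\label{S}
\dist(\phi_ax,\phi_bx)\ge\eta^{1/2}\min(1,|a-b|)\qquad\text{for all }a,b\in[0,2n]
\end{equation}
tends to $1$.
\end{propo}

\noindent{\it Proof.} In normal coordinates at any point $y$, we have
$\phi_ty=tX(y)+O(t^2|X(y)|)$ for $t$ small, uniformly in $y$. So there is $s_0>0$ such that
$$\dist(y,\phi_ty)\ge\half|t|\,|X(y)|\qquad\text{for all }y\in M,\ |t|\le s_0 .$$
For $(n,\kappa/4)$-tempered points and large $n$, this gives \eqref{S} when $|a-b|\le s_0$.

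Suppose now that $\dist(\phi_ax,\phi_bx)\le\eta^{1/2}$, with $a,b\in[0,2n]$ and $b-a\ge s_0$. Put
$\ell=\kappa n/(4\lambda)$. Then $\dist(\phi_tx,\phi_{t-(b-a)}x)\le\eta^{1/4}$ for $t\in[b,b+\ell]$.
Rounding $b$ up and $b-a$ down to the grid $n^{-2}\Z$, we see that $x$ belongs to one of the sets
$$Y(b,q)=\{x\ :\ \dist(\phi_tx,\phi_{t-q}x)\le C_0n^{-2}\ \text{ for }b\le t\le b+\ell-1\}.$$
Here $C_0=1+\|X\|_\infty$, and $b,q\in n^{-2}\Z$ satisfy $s_0/2\le q\le b\le2n+1$. There are $O(n^6)$
such sets.

Take $\sigma<\min(h/2,\,h\kappa/(32\lambda))$, and let $\delta_1$ and $Z$ be as in \eqref{bk}. Any time
in $[b,b+\ell-1]$ is brought back into $[0,b]$ by subtracting $q$ a number of times which is $O(n)$.
For a point of $Y(b,q)$, each subtraction moves the orbit by at most $C_0n^{-2}$. Therefore, for $n$
large and $x\in Y(b,q)$,
$$Y(b,q)\cap B_b(x,\delta_1)\subset B_{b+\ell-1}(x,2\delta_1).$$
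Choose a maximal $(b,\delta_1)$-separated subset of $Z\cap Y(b,q)$. By the first bound in \eqref{bk},
it has at most $Ce^{(h+\sigma)b}$ points. The balls $B_b(\cdot,\delta_1)$ around these points cover
$Z\cap Y(b,q)$, so the second bound in \eqref{bk} gives
$$\nu\big(Z\cap Y(b,q)\big)\le Ce^{(h+\sigma)b-(h-\sigma)(b+\ell)}\le Ce^{4\sigma n-h\ell/2}.$$
By the choice of $\sigma$, this is exponentially small in $n$. The union of the sets $Y(b,q)$ thus has
measure at most $\sigma+o(1)$, and $\sigma$ is arbitrarily small. $\square$

\section{Proof in the general case}

We now prove Theorem \ref{key}. By assumption there is an integer $k\ge r$ such that
$\mathrm E(\gamma,r,K)$ holds whenever $\|\rho-1\|_{C^k}$ is small enough.

Fix $0<\tau\le1/20$, and let $\kappa_1$ be given by Proposition \ref{mass}. Choose $\kappa>0$ with
$(k+3)\kappa\le\min(\kappa_1,\tau)$, and set $\varepsilon=\kappa/(100\lambda)$. For a large integer $n$
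we use the three scales
$$\eta=e^{-\kappa n},\qquad\delta=\eta^{k+3},\qquad
\xi\in2\pi\Z\cap[\eta^{-k-1},2\eta^{-k-1}].$$
Note that $\delta\ge e^{-\tau n}$. The constants $c,C>0$ below may depend on $\tau$ and $\kappa$. They do
not depend on $n$, nor on the points and signs under consideration.

\subsection{A family of time changes}
Pick a point of the support of $\nu$ which is neither fixed nor periodic, and a small disc
$w\mapsto\iota(w)$, $w\in\R^{d-1}$, centred at this point and transverse to $X$. For $R>0$ small
enough, the map
$$(s,w)\longmapsto\phi_s(\iota(w)),\qquad|s|\le1/\tau,\quad|w|\le4R,$$
is an embedding. In these coordinates $X=\partial_s$. Define
$$\Sigma=\{s=0,\ |w|<4R\},\qquad\Sigma_0=\{s=0,\ |w|<R\},$$
$$U=\{|s|<2,\ |w|<4R\},\qquad Q=\{|s|\le1,\ |w|\le3R\}.$$
Two crossings of $\Sigma$ by the same orbit are at least $2/\tau$ apart in time. In particular
$\nu(U)\le2\tau$, and for large $n$ an orbit of length $n$ crosses $\Sigma$ at most $\tau n$ times.

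Let $\alpha\ge0$ be a smooth function supported in $(-1,1)$ with $\int\alpha=1$. Let $\beta\ge0$ be a
smooth function supported in $(-1,1)^{d-1}$ with $\sum_{q\in\Z^{d-1}}\beta(\cdot-q)=1$. The set of
cells is $\PP=\{p\in\eta\Z^{d-1}:|p|\le2R\}$. For $p\in\PP$ and $\theta\in\{-1,1\}^\PP$, put
$$\omega_p(s,w)=\alpha(s)\,\beta\Big(\frac{w-p}\eta\Big),\qquad
\rho_\theta=1+\xi^{-1}\sum_{p\in\PP}\theta_p\,\omega_p .$$
The functions $\omega_p$ are supported in $Q$, with bounded overlap. Hence
$\|\rho_\theta-1\|_{C^k}\le C\xi^{-1}\eta^{-k}\le C\eta$, and every $\rho_\theta$ satisfies
$\mathrm E(\gamma,r,K)$ for $n$ large. We have
\begin{equation}\label{clock}
\rho_\theta^{(u)}(y)=u+\xi^{-1}\sum_{p\in\PP}\theta_pA_p(y,u),\qquad
A_p(y,u)=\int_0^u\omega_p(\phi_ty)\,dt .
\end{equation}
If $y$ and $\phi_uy$ lie outside $Q$, then $A_p(y,u)$ is the sum of the numbers $\beta((w-p)/\eta)$ over
the points $(0,w)$ at which this piece of orbit crosses $\Sigma$.

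\subsection{Reference orbits}
Let $Z$ and $\delta_1$ be given by \eqref{bk} with $\sigma=\tau$. Let $\GG_n$ be the set of points
$x\in Z$ with the following properties:
\begin{enumerate}[(G1)]
\item $x$ is $(n,\varepsilon)$-tempered and satisfies \eqref{S};
\item $x\notin U$ and $\phi_nx\notin U$;
\item the times at which the orbit of $x$ crosses $\Sigma_0$ cut $[0,n]$ into intervals of length at
most $2\varepsilon n$;
\item $\mu(B_n(x,\delta))\ge e^{-(\Lambda+\tau)n}$.
\end{enumerate}
The open set $\{|s|<1,\ |w|<R\}$ has positive $\nu$-measure, so by Birkhoff's theorem almost every
point satisfies (G3) for all large $n$. Together with Propositions \ref{mass} and \ref{simple}, this
gives
$$\nu(\GG_n)\ge1-\tau-4\tau-\tfrac1{10}-o(1)\ge\half .$$

For $x\in\GG_n$, let $t_1<\dots<t_L$ be the crossing times in (G3), and put $t_0=0$, $t_{L+1}=n$. Then
$L\le\tau n$ and
$$2\le t_{j+1}-t_j\le2\varepsilon n\qquad(0\le j\le L).$$
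Write $\phi_{t_j}x=(0,w_j)$ for $1\le j\le L$, and choose $p_j\in\PP$ with
$\beta((w_j-p_j)/\eta)\ge2^{1-d}$. By \eqref{S}, no cell is met at two different crossings of $\Sigma$.
So the set
$$S(x)=\{p_1,\dots,p_L\}$$
has exactly $L$ elements, and
\begin{equation}\label{Ax}
\begin{gathered}
0\le A_p(x,n)\le1\ \text{ for all }p,\qquad\sum_{p\in\PP}A_p(x,n)\le\tau n,\\
A_p(x,n)\ge2^{1-d}\ \text{ for }p\in S(x).
\end{gathered}
\end{equation}

We say that a pair $(y,u)$ is \emph{close to $x$} if $y\in B_n(x,\delta\eta^{-1/4})$ and
$|u-n|\le\delta\eta^{-1/4}$. The following lemma is the main step. An orbit which visits all the
cells of $S(x)$ in the allotted time has to visit them in the right order, and has no time left for a
detour.

\begin{lem}\label{order}
Let $n$ be large and $x\in\GG_n$. Assume that
$$0\le u\le n+1,\qquad\dist(y,x)\le5\delta,\qquad\dist(\phi_uy,\phi_nx)\le5\delta,$$
and that $A_p(y,u)>0$ for all $p\in S(x)$. Then $(y,u)$ is close to $x$.
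\end{lem}

\noindent{\it Proof.} By (G2), the points $y$ and $\phi_uy$ lie outside $Q$. For $1\le j\le L$, there is
therefore a time $u_j\in(0,u)$ at which the orbit of $y$ crosses $\Sigma$ within $C\eta$ of $(0,p_j)$.
Setting $u_0=0$ and $u_{L+1}=u$, we have
$$\dist(\phi_{u_j}y,\phi_{t_j}x)\le C\eta\qquad(0\le j\le L+1).$$
List the indices $0,\dots,L+1$ by increasing value of $u_j$. The list starts with $0$ and ends with
$L+1$. For $0\le i\le L$, let $i'$ be the index that follows $i$ in the list, and put
$g_i=u_{i'}-u_i\ge0$.

Suppose that $g_i\le3\varepsilon n$. Then
$$\dist(\phi_{t_i+g_i}x,\phi_{t_{i'}}x)\le C\eta\,(e^{3\lambda\varepsilon n}+1)\le\eta^{9/10},$$
and \eqref{S} yields
\begin{equation}\label{gap}
|t_i+g_i-t_{i'}|\le\eta^{2/5}.
\end{equation}
Since $g_i\ge0$ and $|t_{i'}-t_i|\ge2$, this forces $i'>i$. In particular
$g_i\ge t_{i+1}-t_i-\eta^{2/5}$.

If instead $g_i>3\varepsilon n$, then $g_i\ge t_{i+1}-t_i+\varepsilon n$. Summing over $i$, we find
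$$n+1\ \ge\ u=\sum_{i=0}^Lg_i\ \ge\ n-n\eta^{2/5}+\varepsilon n\cdot\#\{i:g_i>3\varepsilon n\}.$$
For $n$ large, the second case therefore never occurs. Thus $i'>i$ for every $i$, which means that
$i'=i+1$.

Adding up the estimates \eqref{gap}, we get $|u_j-t_j|\le n\eta^{2/5}$ for all $j$. In particular
$|u-n|\le\eta^{1/3}$. For $t\in[t_j,t_{j+1}]$,
\begin{align*}
\dist(\phi_ty,\phi_tx)
&\le\|X\|_\infty|u_j-t_j|+\dist\big(\phi_{t-t_j}\phi_{u_j}y,\ \phi_{t-t_j}\phi_{t_j}x\big)\\
&\le Cn\eta^{2/5}+\eta^{9/10}\le\eta^{1/3}.
\end{align*}
We conclude with Lemma \ref{shadow}. $\square$

\bigskip\noindent
We can now select the reference orbits. By \eqref{bk}, a maximal $(n,\delta_1)$-separated subset of
$\GG_n$ has at least $ce^{(h-\tau)n}$ points. Cover $M$ by $C\delta^{-d}$ balls of radius $\delta$. By the
pigeonhole principle, there are points $z,z'\in M$ and an $(n,\delta_1)$-separated set
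$\CC\subset\GG_n$ such that
\begin{equation}\label{count}
\#\CC\ge c\,\delta^{2d}e^{(h-\tau)n},
\end{equation}
and such that $\dist(x,z)\le\delta$ and $\dist(\phi_nx,z')\le\delta$ for all $x\in\CC$.

The sets $S(x)$, $x\in\CC$, are pairwise distinct. Indeed, if $S(x')=S(x)$, then Lemma \ref{order}
applies to the pair $(x',n)$. It gives $x'\in B_n(x,\delta_1)$, whence $x'=x$.

\subsection{Walsh coefficients}
Choose a smooth function $0\le G\le1$, equal to $1$ on the ball $B(z,3\delta)$ and supported in
$B(z,4\delta)$, with $\|G\|_{C^r}\le C\delta^{-r}$. Choose $F$ in the same way around $z'$. Set
$$\psi(t)=e^{i\xi(t-n)}\,\mathbf 1_{[n-1/2,\,n+1/2]}(t),$$
so that $\int\psi=0$, because $\xi\in2\pi\Z$. We consider the function
$$I(\theta)=\int_M\!\int_0^\infty\psi\big(\rho_\theta^{(u)}(y)\big)F(\phi_uy)G(y)\,du\,d\mu(y).$$
Since $k\ge r$, the functions $1/\rho_\theta$ are uniformly bounded in $C^r$. By \eqref{cov} and
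$\mathrm E(\gamma,r,K)$,
\begin{equation}\label{upper}
|I(\theta)|\le C\delta^{-2r}e^{-\gamma n}\qquad\text{for all }\theta .
\end{equation}

\begin{propo}\label{coef}
For $n$ large and all $x\in\CC$, we have
$$|\widehat I(S(x))|\ge c\,\delta\,e^{-(\Lambda+(d+4)\tau)n}.$$
\end{propo}

\noindent{\it Proof.} Write $S=S(x)$ and $L=|S|$. Then
$$\widehat I(S)=\int_M\!\int_0^\infty m(y,u)\,F(\phi_uy)G(y)\,du\,d\mu(y),$$
where
$$m(y,u)=\E\Big[\psi\big(\rho_\theta^{(u)}(y)\big)\prod_{p\in S}\theta_p\Big].$$
If $u>n+1$, then $\rho_\theta^{(u)}(y)\ge u(1-C\xi^{-1})>n+\half$ for all $\theta$, and $m(y,u)=0$. If
$A_p(y,u)=0$ for some $p\in S$, then $\rho_\theta^{(u)}(y)$ does not depend on $\theta_p$, and again
$m(y,u)=0$. By Lemma \ref{order}, the integrand therefore vanishes unless $(y,u)$ is close to $x$.

Let $(y,u)$ be close to $x$, and write $A_p=A_p(y,u)$. The functions $\omega_p$ and $\sum_p\omega_p$ are
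uniformly bounded and $C\eta^{-1}$-Lipschitz. So $A_p$ and $\sum_pA_p$ differ from their values at
$(x,n)$ by at most $Cn\delta\eta^{-5/4}=o(1)$. By \eqref{Ax},
$$0\le A_p\le\tfrac32\ \text{ for all }p,\qquad\sum_pA_p\le\tau n+1,\qquad
A_p\ge2^{-d}\ \text{ for }p\in S .$$
Formula \eqref{clock} now shows that $|\rho_\theta^{(u)}(y)-n|<\half$ for every $\theta$. The cutoff in
$\psi$ is thus inactive, and \eqref{walsh} gives
$$i^{-L}m(y,u)=e^{i\xi(u-n)}\prod_{p\in S}\sin A_p\prod_{p\notin S}\cos A_p .$$
The phase is small, since $\xi|u-n|\le2\eta^{7/4}$. On $[0,\frac32]$ we have $\sin A\ge A/2$ and
$\cos A\ge e^{-2A}$. As $L\le\tau n$, we obtain
$$\Re\big(i^{-L}m(y,u)\big)\ \ge\ \half\,2^{-(d+1)\tau n}e^{-2(\tau n+1)}\ \ge\ c\,e^{-(d+3)\tau n}.$$

All the contributions to $\Re(i^{-L}\widehat I(S))$ are therefore nonnegative. We keep only the pairs
with $y\in B_n(x,\delta)$ and $|u-n|\le\delta/\|X\|_\infty$. They are close to $x$, and they satisfy
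$F(\phi_uy)G(y)=1$. Hence
$$|\widehat I(S)|\ge c\,\delta\,e^{-(d+3)\tau n}\,\mu\big(B_n(x,\delta)\big),$$
and we conclude by (G4). $\square$

\subsection{End of the proof}
We apply \eqref{parseval}, keeping only the distinct sets $S(x)$, $x\in\CC$. By \eqref{count},
\eqref{upper} and Proposition \ref{coef},
$$C\delta^{-4r}e^{-2\gamma n}\ \ge\ c\,\delta^{2d+2}\,e^{(h-\tau)n}\,e^{-2(\Lambda+(d+4)\tau)n}$$
for all large $n$. Recalling that $\delta\ge e^{-\tau n}$ and letting $n\to\infty$, we get
$$2\gamma\le2\Lambda-h+(4r+4d+11)\,\tau .$$
Since $\tau$ is arbitrarily small, $\gamma\le\Lambda-\half h$. This proves Theorem \ref{key}. $\square$

\bigskip\noindent
We finish with the bounds given by Theorem \ref{main1} for some classical flows which are not
Anosov. Each entry is an upper bound for $\mu(\rho)\gamma(\rho)$, valid for generic $\rho$. The Lorenz
field is understood to be extended smoothly to the three-sphere.

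\medskip
\begin{center}
\begin{tabular}{|p{7.2cm}|p{4.4cm}|}
\hline
Flow and measure & Bound\\
\hline
Frame flow of a closed hyperbolic $m$-manifold, $m\ge3$, Haar measure & $(m-1)/2$\\
\hline
Ergodic flow $\exp(tH)$ of positive entropy on a compact quotient of a Lie group by a lattice, Haar
measure & half the sum of the positive real parts of the eigenvalues of $\operatorname{ad}H$\\
\hline
Lorenz attractor, SRB measure & half the positive Lyapunov exponent\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{Ab} L.~M. Abramov, \emph{On the entropy of a flow}, Dokl. Akad. Nauk SSSR 128 (1959).

\bibitem{AM} V. Ara\'ujo and I. Melbourne, \emph{Exponential decay of correlations for nonuniformly
hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor},
Ann. Henri Poincar\'e 17 (2016).

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press,
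2007.

\bibitem{BR} S. Ben Ovadia and F. Rodriguez Hertz, \emph{Neutralized local entropy and dimension
bounds for invariant measures}, Int. Math. Res. Not. (2024), arXiv:2302.10874.

\bibitem{BK} M. Brin and A. Katok, \emph{On local entropy}, in Geometric Dynamics, Lecture Notes in
Math. 1007, Springer, 1983.

\bibitem{DKR} D. Dolgopyat, A. Kanigowski and F. Rodriguez Hertz, \emph{Exponential mixing implies
Bernoulli}, Ann. of Math. 199 (2024), arXiv:2106.03147.

\bibitem{DP} D. Dolgopyat and M. Pollicott, \emph{Addendum to ``Periodic orbits and dynamical
spectra''}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem{FT} F. Faure and M. Tsujii, \emph{The semiclassical zeta function for geodesic flows on
negatively curved manifolds}, Invent. Math. 208 (2017).

\bibitem{FW} F. Faure and T. Weich, \emph{Global normal form and asymptotic spectral gap for open
partially expanding maps}, Comm. Math. Phys. 356 (2017).

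\bibitem{Go} L. Gossart, \emph{Flat traces for a random partially expanding map}, arXiv preprint,
2019.

\bibitem{GL} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic
Theory Dynam. Systems 26 (2006).

\bibitem{JiZh} N. Jiang and W. Zhang, \emph{A smooth autonomous flow with exponential mixing on the
three-torus}, arXiv:2610.15717.

\bibitem{JT} L. Jin and Z. Tao, \emph{Counting Pollicott--Ruelle resonances for Axiom A flows},
arXiv:2306.02297.

\bibitem{JZ} L. Jin and M. Zworski, \emph{A local trace formula for Anosov flows}, with an appendix by
F. Naud, Ann. Henri Poincar\'e 18 (2017).

\bibitem{Lind} D. Lind, \emph{Dynamical properties of quasihyperbolic toral automorphisms}, Ergodic
Theory Dynam. Systems 2 (1982).

\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120
(1965).

\bibitem{N1} F. Naud, \emph{Entropy and decay of correlations for real analytic semi-flows}, Ann.
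Henri Poincar\'e 10 (2009).

\bibitem{N2} F. Naud, \emph{Heat kernel and rates of mixing for compact extensions of expanding
maps}, arXiv preprint, 2011.

\bibitem{OW} D. Ornstein and B. Weiss, \emph{Entropy and data compression schemes}, IEEE Trans.
Inform. Theory 39 (1993).

\bibitem{Ra} M. Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory
Dynam. Systems 7 (1987).

\bibitem{Sh} E. Shchetka, \emph{Mixing rates for analytic observables: toral endomorphisms and Anosov
Blaschke deformations}, arXiv:2610.19019.

\bibitem{TC} \emph{Exponential mixing for smooth time changes of partially hyperbolic homogeneous
flows}, preprint, arXiv:2612.40993.

\end{thebibliography}

\end{document}
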